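\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\tw}{tw}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bt}{\mathbf{t}}

\title{Ramsey properties of structured hypergraphs:\\ two, three and four colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A central problem of Ramsey theory is to decide how many vertices force a monochromatic set of size $t$ in a coloring of triples. For two, three and four colors, the best known lower bounds are $2^{\Omega(t^2)}$, $2^{t^{\Omega(\log t)}}$ and $2^{2^{\Omega(t)}}$. The best upper bound is doubly exponential in all three cases, and Erd\H{o}s conjectured that this is the truth already for two colors.

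We prove that among colorings whose VC-dimension is polynomial in $t$, it is the three \emph{lower} bounds that have the correct form. This class contains the three record constructions, and all algebraic and semi-algebraic colorings of polynomial complexity. More precisely, in VC-dimension $k$, we show that $2^{O(kt^2\log t)}$ vertices suffice for two colors and $2^{kt^{O(\log t)}}$ suffice for three, whereas four colors require $2^{2^{\Omega(t)}}$ vertices when $k=O(t)$. As a consequence, the exponent at the top of the tower in the semi-algebraic Ramsey theorem of Conlon, Fox, Pach, Sudakov and Suk can be taken to be $2+o(1)$, whatever the complexity.

In the other direction, we show that algebraic methods nearly match the random coloring. We construct in deterministic polynomial time a $3$-uniform hypergraph on $2^{\Omega(t^2/\log t)}$ vertices with no clique or independent set of size $t$.
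\end{abstract}

\section{Introduction}

Let $R_r(t;q)$ be the least $N$ such that every coloring of the $r$-element subsets of an $N$-element set with $q$ colors has a monochromatic set of size $t$. For graphs, the estimate $R_2(t;2)=2^{\Theta(t)}$ goes back to Erd\H{o}s and Szekeres \cite{ESz} and Erd\H{o}s \cite{E47}. For triples, the best known bounds are still those of Erd\H{o}s, Hajnal and Rado \cite{EHR,ER},
$$2^{ct^2}\le R_3(t;2)\le 2^{2^{Ct}}.$$
Erd\H{o}s conjectured that the upper bound is correct and offered \$500 for a proof. The lower bound comes from the random coloring, so it is natural to look for structured colorings that do as well or better.

A rich source of such colorings is provided by polynomials. An $r$-uniform hypergraph is \emph{algebraic of complexity $(n,d,m)$} if its vertices are points of $\F^n$ for a field $\F$, and whether $r$ vertices form an edge depends only on which of $m$ given polynomials of degree at most $d$ vanish on them. It is \emph{semi-algebraic} if $\F=\mathbb{R}$ and the signs of the polynomials may be used too. Sudakov and Tomon \cite{ST} asked how complex such a hypergraph must be to have good Ramsey properties. They proved that algebraic hypergraphs of bounded complexity contain cliques or independent sets of polynomial size.

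We study their question for a more general measure of complexity, which we allow to grow. The \emph{link} $N(v)$ of a vertex $v$ is the family of $(r-1)$-element sets that form an edge with $v$. The \emph{VC-dimension} of the hypergraph is the largest size of a family $\mathcal{U}$ of $(r-1)$-element sets such that every subfamily of $\mathcal{U}$ has the form $\mathcal{U}\cap N(v)$. A coloring has VC-dimension at most $k$ if each of its color classes does. Every hypergraph on $N$ vertices has VC-dimension at most $\log_2N$. By the standard bounds on zero-patterns and sign-patterns \cite{RBG,W}, algebraic and semi-algebraic hypergraphs of complexity $(n,d,m)$ have VC-dimension $O_r(n\log(2dm))$.

\subsection{Two, three and four colors}

The main evidence for the conjecture of Erd\H{o}s is that it is true for four colors. Indeed, the stepping-up construction of Erd\H{o}s and Hajnal (see \cite{GRS}) gives $R_3(t;4)\ge 2^{2^{ct}}$. With a variant of this construction, Conlon, Fox and Sudakov \cite{CFS} proved that $R_3(t;3)\ge 2^{t^{c\log t}}$. These colorings are very simple: their VC-dimensions are $O(t)$ and $O(\log^2t)$, respectively. Our main result shows that nothing comparable can be done with two colors.

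\begin{theorem}\label{thm:two}
There is an absolute constant $C$ such that the following holds for all $k\ge1$ and $s,t\ge2$. Every $3$-uniform hypergraph of VC-dimension at most $k$ on at least
$$2^{Ck\,st\log(st)}$$
vertices contains a clique of size $s$ or an independent set of size $t$.
\end{theorem}

Thus, if a $3$-uniform hypergraph on $N$ vertices witnesses the conjecture of Erd\H{o}s, then its VC-dimension is $(\log N)^{1-o(1)}$, which is almost as large as possible. If it is algebraic or semi-algebraic, then $n\log(2dm)$ is exponential in $t$. By comparison, the four-color construction has VC-dimension $O(\log\log N)$.

For three colors, our method shows that the bound of Conlon, Fox and Sudakov is optimal among colorings of small VC-dimension, up to the constant $c$.

\begin{theorem}\label{thm:three}
There is an absolute constant $C$ such that the following holds for all $k\ge1$ and $t\ge2$. Every $3$-coloring of VC-dimension at most $k$ of the triples of a set of size at least $2^{kt^{C\log t}}$ has a monochromatic set of size $t$.
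\end{theorem}

Let $R^{k}_r(t;q)$ be defined as $R_r(t;q)$, but with only colorings of VC-dimension at most $k$ allowed. We obtain three different rates of growth.

\begin{corollary}\label{cor:rates}
If $t^2\le k\le t^{O(1)}$, then
$$R_3^k(t;2)=2^{t^{\Theta(1)}},\qquad R_3^k(t;3)=2^{t^{\Theta(\log t)}},\qquad R_3^k(t;4)=2^{2^{\Theta(t)}}.$$
\end{corollary}

Conlon, Fox and R\"odl \cite{CFR} found sparse hypergraphs, the hedgehogs, whose Ramsey numbers depend strongly on the number of colors. Corollary \ref{cor:rates} exhibits this phenomenon for complete hypergraphs, in a class of colorings that contains the best known construction for each of the three problems.

\subsection{Ramsey properties of semi-algebraic hypergraphs}

Write $\tw_1(x)=x$ and $\tw_{i+1}(x)=2^{\tw_i(x)}$. Let $R_r^{n,d,m}(t)$ be the two-color Ramsey number for semi-algebraic $r$-uniform hypergraphs of complexity $(n,d,m)$. Conlon, Fox, Pach, Sudakov and Suk \cite{CFPSS} showed that
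$$\tw_{r-1}(ct)\le R_r^{n,d,m}(t)\le\tw_{r-1}(t^{C}),$$
where $C$ depends on the complexity, and the lower bound holds once the complexity is large in terms of $r$. For polynomials of low degree, see Jin and Tomon \cite{JT} and Adibelli and Tomon \cite{AT}.

The upper bound is proved by reducing the problem to graphs. The same reduction works for bounded VC-dimension \cite{CST,FPS}, where it can be combined with the theorem of Nguyen, Scott and Seymour \cite{NSS} that graphs of bounded VC-dimension have cliques or independent sets of polynomial size. With the recent estimate of Sun, Wang and Zeng \cite{SWZ}, this gives $C=k^{O(k)}$ in VC-dimension $k$. The exponent for graphs necessarily deteriorates as $k$ grows, so this route cannot give an absolute constant. Theorem \ref{thm:two} does.

\begin{theorem}\label{thm:tower}
For every $r\ge3$ there is a constant $C_r$ such that for all $k\ge1$ and $t\ge2$,
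$$R_r^k(t;2)\le\tw_{r-1}(C_r\,k\,t^2\log t).$$
In particular, $R_r^{n,d,m}(t)\le\tw_{r-1}\big(O_r(n\log(2dm))\cdot t^2\log t\big)$.
\end{theorem}

For comparison, the best known lower bound for \emph{arbitrary} $r$-uniform hypergraphs is $\tw_{r-1}(ct^2)$.

\subsection{A constructive lower bound}

Erd\H{o}s also asked for constructions that match the probabilistic lower bounds, and this question motivated \cite{ST}. For graphs it is open. Following Chattopadhyay and Zuckerman \cite{CZ}, Li \cite{Li} constructed $N$-vertex graphs whose cliques and independent sets have size $(\log N)^{O(1)}$. Recent algebraic constructions in the off-diagonal case can be found in \cite{IM,V}. For triples, we attain the exponent of the random hypergraph.

\begin{theorem}\label{thm:construct}
There is a deterministic algorithm which, given $N$, runs in time $N^{O(1)}$ and outputs a $3$-uniform hypergraph on $N$ vertices whose cliques and independent sets have size $O(\sqrt{\log N\log\log N})$. With running time $N^{O(\log\log N)}$, the bound improves to $O(\sqrt{\log N})$.
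\end{theorem}

This is a constructive proof of $R_3(t;2)\ge2^{ct^2/\log t}$. Here ``constructive'' means that the whole hypergraph is produced in polynomial time, which is weaker than deciding adjacency in polylogarithmic time as in \cite{CZ,Li}. The method of conditional expectations needs time $N^{O(\sqrt{\log N})}$ to match the random hypergraph. Combined with a product construction (Lemma \ref{lem:product}), it gives the bound $O((\log N)^{2/3})$ in polynomial time, and we know of no better earlier bound.

\medskip

In Section \ref{sec:tools}, we show that every coloring of small VC-dimension resembles a stepping-up coloring. Section \ref{sec:ramsey} uses this to prove Theorems \ref{thm:two}, \ref{thm:three} and \ref{thm:tower} and Corollary \ref{cor:rates}. Section \ref{sec:construct}, which can be read independently, contains the proof of Theorem \ref{thm:construct}. We close with some remarks and open problems.

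\section{Properties of colorings of small VC-dimension}\label{sec:tools}

\subsection{Notation and preliminaries}

Logarithms are to base $2$. A \emph{random part} of a partition is always chosen with probability proportional to its size.

In this section and in Section \ref{sec:embed}, we fix $q\in\{2,3\}$, an integer $k\ge2$, a set $V$ of size $N$, and a coloring $\phi$ of the triples of $V$ with colors $1,\dots,q$. We assume that the color classes $1,\dots,q-1$ have VC-dimension at most $k$. We regard $\phi$ as a symmetric function on $V^3$, with $\phi(x,y,z)=0$ if $x,y,z$ are not distinct.

For $0\le c\le q-1$, let $N_c(x)$ be the set of pairs $\{y,z\}$ of distinct vertices with $\phi(x,y,z)=c$. Each of the $q$ families $\{N_c(x):x\in V\}$ has VC-dimension at most $k$. For $c=0$, this holds because every pair lies in only two of the sets $N_0(x)$.

The VC-dimension enters through the packing lemma of Haussler \cite{H}.

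\begin{lemma}\label{lem:haussler}
Let $\mu$ be a probability measure on a finite set, let $0<\gamma<1$, and let $\mathcal{F}$ be a family of subsets of VC-dimension at most $k$. If $\mu(A\triangle B)\ge\gamma$ for all distinct $A,B\in\mathcal{F}$, then $|\mathcal{F}|\le e(k+1)(2e/\gamma)^k\le(30/\gamma)^k$.
\end{lemma}

\subsection{Random partitions}

The next lemma is a simple relative of the partitions with low crossing number of Chazelle and Welzl \cite{CW}.

\begin{lemma}\label{lem:partition}
Let $0<\epsilon<1$ and $L=\lceil1/\epsilon\rceil(180/\epsilon)^{3k}$. Every nonempty $P\subset V$ has a random partition into at most $L$ parts with the following properties.
\begin{enumerate}
\item[(i)] Let $x,x'$ be independent uniform vertices of a random part. Then for all fixed $y,z\in V$, we have $\phi(x,y,z)\ne\phi(x',y,z)$ with probability at most $\epsilon$.
\item[(ii)] Any two distinct vertices of $P$ lie in the same part with probability at most $\epsilon$.
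\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ be a probability measure on the pairs of $V$. For each $0\le c\le q-1$, take a maximal subfamily of $\{N_c(x):x\in P\}$ whose members are at $\mu$-distance at least $\epsilon/6$ from each other. Assign to every $x\in P$ a member at distance less than $\epsilon/6$ from $N_c(x)$. Partition $P$ according to the $q$ assigned sets. By Lemma \ref{lem:haussler}, there are at most $(180/\epsilon)^{3k}$ parts. If $x,x'$ are in the same part, then the pairs $\{y,z\}$ with $\phi(x,y,z)\ne\phi(x',y,z)$ have measure at most $q\epsilon/3\le\epsilon$.

Consider the zero-sum game in which one player picks a partition of $P$ into at most $(180/\epsilon)^{3k}$ parts, the other picks a pair $\{y,z\}$, and the first pays the probability in (i). We have shown that the first player can answer every mixed strategy $\mu$ at cost at most $\epsilon$. By the minimax theorem, some random partition satisfies (i) for all $y\ne z$. The case $y=z$ is trivial.

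To get (ii), give the vertices independent uniform labels from a set of size $\lceil1/\epsilon\rceil$, and refine the partition by these labels. The probability in (i) is the expectation of $1-\sum_{c=0}^qp_c^2$, where $p_c$ is the proportion of vertices $x$ in the random part with $\phi(x,y,z)=c$. By convexity, refining does not increase it.
\end{proof}

\subsection{Partition trees}

A \emph{partition tree of depth $M$} is a sequence of partitions $\mathcal{P}_0=\{V\},\mathcal{P}_1,\dots,\mathcal{P}_M$ of $V$, each refining the previous one. The parts of $\mathcal{P}_i$ are the \emph{cells} of level $i$. Cells of different levels are regarded as different, and children and descendants are defined in the obvious way. A \emph{fork} is an ordered pair $(A,B)$ of children of the same cell $P$, which we call its \emph{base}. The fork is \emph{below} the cell $D$ if $P$ is $D$ or a descendant of $D$. In this case, set
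$$\omega_D(A,B)=\frac{|P|}{|D|}\cdot\frac{|A|}{|P|}\cdot\frac{|B|}{|P|}.$$
On the forks below $D$ whose base has a given level, $\omega_D$ is a probability distribution. It is obtained by choosing a random cell of that level in $D$, and then two independent random children. In particular, all forks below $D$ together have $\omega_D$-measure at most $M$.

\begin{definition}
Let $0<\eta<1/2$. Given a fork $v=(A',B')$ and a cell $B$, say that $(v,B)$ \emph{has color} $c\in[q]$ if $\phi=c$ on at least a $1-\eta$ fraction of $A'\times B'\times B$. A fork $(A,B)$ is \emph{$\eta$-good} if $A\ne B$, the forks $v$ below $A$ for which $(v,B)$ has no color have $\omega_A$-measure at most $1$, and the same holds with $A$ and $B$ exchanged.
\end{definition}

In a stepping-up coloring, the color of a triple depends only on the two places where its vertices separate in a binary tree. The following lemma gives an approximate version of this for our coloring $\phi$.

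\begin{lemma}\label{lem:tree}
There is an absolute constant $C$ such that if $M\ge2$, $0<\eta<1/2$ and $N\ge(M/\eta)^{CkM}$, then there is a partition tree of depth $M$ whose $\eta$-good forks have $\omega_V$-measure at least $M-1$.
\end{lemma}

\begin{proof}
Let $\epsilon=\eta/(16M^2)$, and let $L$ be as in Lemma \ref{lem:partition}. If $C$ is large, then $N\ge L^{2M}/\epsilon$. We build the tree at random, using two partitions for each level. Every cell of level less than $M$ is first split into \emph{pieces} by Lemma \ref{lem:partition}. Every piece is then split by Lemma \ref{lem:partition} again, and the resulting sets are the children of the cell. Each partition uses fresh randomness. There are at most $L^{2M}$ cells on any level, so a random cell $P$ of that level satisfies $\mathbb{E}(1/|P|)\le L^{2M}/N\le\epsilon$.

Fix $0\le i<j<M$. Choose a fork $(A,B)$ with base on level $i$ according to $\omega_V$. Then choose a fork $v=(A',B')$ below $A$ with base on level $j$ according to $\omega_A$. Denote by $\hat A,\hat B,\hat A',\hat B'$ the pieces from which these four cells were cut. The pieces $\hat A$ and $\hat B$ are distributed as the pieces containing two independent uniform vertices of the base. Hence, by (ii) and the previous paragraph, $\mathbb{P}(\hat A=\hat B)\le2\epsilon$. Similarly, $\mathbb{P}(\hat A'=\hat B')\le2\epsilon$.

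Suppose that neither of these events occurs. Then $\hat A',\hat B',\hat B$ are pairwise disjoint, and they can be sampled without revealing how any of them is partitioned. Condition on these three pieces. Let $(x,y,z)$ and $(x',y',z')$ be independent uniform elements of $A'\times B'\times B$. The pairs $(x,x')$, $(y,y')$ and $(z,z')$ are now independent, and each is distributed as in (i). Changing one coordinate at a time, we get
$$\mathbb{P}\big(\phi(x,y,z)\ne\phi(x',y',z')\big)\le3\epsilon.$$
The value $0$ does not occur on $A'\times B'\times B$. So if $(v,B)$ has no color, the two values differ with probability more than $\eta$. Altogether, $(v,B)$ has no color with probability at most $4\epsilon+3\epsilon/\eta\le7\epsilon/\eta$.

Sum this over $j$, and use Markov's inequality and the symmetry between $A$ and $B$. For every $0\le i<M$, the fork $(A,B)$ fails to be $\eta$-good with probability at most $2\epsilon+14M\epsilon/\eta\le1/M$. Summing over $i$, the expected $\omega_V$-measure of the forks that are not $\eta$-good is at most $1$.
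\end{proof}

\section{A Ramsey-type result for hypergraphs of small VC-dimension}\label{sec:ramsey}

The argument of Erd\H{o}s and Rado adds one vertex at a time to a monochromatic set, and loses a constant fraction of the available levels in each step. We instead join two monochromatic sets found on the two sides of a fork $(A,B)$.

Suppose that each side has $w$ usable levels. Almost every fork below $A$ receives a color from $B$, and vice versa, so $2w$ levels are shared among the colors. With two colors, one of them gets at least $w$ in total. We can then divide the target size between $A$ and $B$ in proportion, with almost no loss. With three colors, either one color dominates one side, or some color is reasonably frequent on both sides. With four colors, the two sides may use disjoint pairs of colors, and this is exactly what happens in the construction of Erd\H{o}s and Hajnal.

\subsection{Joining two cliques}\label{sec:embed}

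Fix $T\ge2$. For $\bt=(t_1,\dots,t_q)\in[T]^q$, let $\bt[c\to s]$ be the vector obtained by replacing $t_c$ with $s$. The following definition isolates the numerical part of the recursion.

\begin{definition}
A function $W:[T]^q\to\mathbb{R}$ is \emph{admissible} if $W(\bt)=0$ whenever some $t_c$ equals $1$, and the following holds for every other $\bt$. We have $W(\bt)\ge10$, and for all nonnegative reals $a_1,\dots,a_q,b_1,\dots,b_q$ with
$$\sum_ca_c\ge W(\bt)-7\qquad\text{and}\qquad\sum_cb_c\ge W(\bt)-7,$$
there are $c\in[q]$ and positive integers $s',s''$ with $s'+s''=t_c$ such that
$$a_c\ge W(\bt[c\to s'])\qquad\text{and}\qquad b_c\ge W(\bt[c\to s'']).$$
\end{definition}

\begin{lemma}\label{lem:main}
There is an absolute constant $C$ such that the following holds. Let $W$ be admissible, let $\bt^*\in\{2,\dots,T\}^q$, and let $M=\lceil W(\bt^*)\rceil+1$. If $N\ge(MT)^{CkM}$, then for some $c\in[q]$ there is a set of size $t^*_c$ all of whose triples have color $c$.
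\end{lemma}

\begin{proof}
Let $\delta=1/(2MT^2)$ and $\eta=\delta^6$, and fix a partition tree given by Lemma \ref{lem:tree}.

A \emph{state} is a quadruple $(D,X,Y,\Gamma)$. Here $D$ is a cell, $X$ is a set of $\eta$-good forks below $D$, $Y$ is a nonempty subset of $D$, and $\Gamma$ is a graph on $V$ without loops. We think of $X$, $Y$ and $\Gamma$ as the forks, vertices and pairs that we may still use. The \emph{weight} of the state is
$$\sum_{(A,B)\in X}\omega_D(A,B)\frac{|A\cap Y|}{|A|}.$$
On each level, a uniform vertex of the first member of a random fork is uniform in $D$. This gives two facts.
\begin{enumerate}
\item[(W1)] The weight is at most $M|Y|/|D|$.
\item[(W2)] Deleting at most $\theta|D|$ vertices from $Y$ decreases the weight by at most $\theta M$.
\end{enumerate}
The state has \emph{defect at most $\kappa$} if for every $(A,B)\in X$, at most a $\kappa$ fraction of the pairs in $A\times B$ are non-edges of $\Gamma$. A \emph{$c$-clique} of the state is a subset of $Y$ which is a clique of $\Gamma$ and all of whose triples have color $c$. Set
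$$\kappa(\bt)=\Big(3T-\sum_ct_c\Big)T\delta^3.$$
We prove the following statement by induction on $\sum_ct_c$.

\begin{quote}
$(*)$ Let $\bt\in[T]^q$. Every state of weight at least $W(\bt)$ and defect at most $\kappa(\bt)$ has a $c$-clique of size $t_c$ for some $c\in[q]$.
\end{quote}

\noindent
This implies the lemma. Indeed, take $D=Y=V$, let $X$ be the set of all $\eta$-good forks, and let $\Gamma$ be complete. This state has weight at least $M-1$ and defect $0$.

If some $t_c$ equals $1$, then any vertex of $Y$ proves $(*)$. So assume that $t_c\ge2$ for all $c$.

\medskip\noindent
\textbf{Step 1. Choosing a fork.} If $P$ is $D$ or a descendant of $D$, let
$$w(P)=\sum_{(A,B)\in X\text{ below }P}\omega_P(A,B)\frac{|A\cap Y|}{|A|}.$$
Among the cells maximizing $w(P)$, choose one of largest level, and write $w=w(P)$. Then $w\ge W(\bt)\ge10$, so $P$ has children, and each child $A$ satisfies $w(A)<w$. Let $A,B$ be independent random children of $P$, and let $\gamma$ be the contribution to $w(P)$ of the forks with base $P$. Then
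$$\mathbb{E}(w-w(A))=\gamma\le\mathbb{P}((A,B)\in X).$$
In particular $\gamma>0$. By Markov's inequality, each of the events $w(A)\le w-3$ and $w(B)\le w-3$ has probability at most $\gamma/3$. Therefore, we can fix a fork $(A,B)\in X$ with $w(A),w(B)\ge w-3$. By (W1),
\begin{equation}\label{eq:dense}
|A\cap Y|\ge\frac7M|A|\qquad\text{and}\qquad|B\cap Y|\ge\frac7M|B|.
\end{equation}

\medskip\noindent
\textbf{Step 2. Choosing a color.} For $c\in[q]$, let $X_c^A$ be the set of forks $v\in X$ below $A$ such that $(v,B)$ has color $c$. Let $w_c(A)$ be their contribution to $w(A)$, and put $a_c=\max\{0,w_c(A)-1\}$. Define $X_c^B$, $w_c(B)$ and $b_c$ symmetrically. Since $(A,B)$ is $\eta$-good,
$$\sum_ca_c\ge w(A)-1-q\ge W(\bt)-7,$$
and likewise for $\sum_cb_c$. Fix $c,s',s''$ as in the definition of admissibility. Note that both $\kappa(\bt[c\to s'])$ and $\kappa(\bt[c\to s''])$ are at least $\kappa(\bt)+T\delta^3$.

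\medskip\noindent
\textbf{Step 3. The clique in $A$.} Say that $x\in A$ \emph{spoils} the fork $(A',B')\in X_c^B$ if $\phi(x,y,z)\ne c$ for more than a $\delta^3$ fraction of the pairs $(y,z)\in A'\times B'$. As $\eta=\delta^6$, each such fork is spoiled by at most $\delta^3|A|$ vertices. Let $Y_A$ be the set of $x\in A\cap Y$ such that
\begin{enumerate}
\item[(a)] $x$ has at most $\delta|B|$ non-neighbors in $B$ in the graph $\Gamma$, and
\item[(b)] the forks spoiled by $x$ have $\omega_B$-measure at most $\delta$.
\end{enumerate}
By Markov's inequality, the proportion of vertices of $A$ violating (a) is at most $\kappa(\bt)/\delta\le3T^2\delta^2\le\delta$. The proportion violating (b) is at most $M\delta^2\le\delta$. Since $2\delta\le1/M$, the set $Y_A$ is nonempty by \eqref{eq:dense}.

Let $\Gamma_A$ consist of the edges $xy$ of $\Gamma$ such that $\phi(x,y,z)\ne c$ for at most $\delta|B|$ vertices $z\in B$. On each fork of $X_c^A$, passing from $\Gamma$ to $\Gamma_A$ removes at most a $\delta^5$ fraction of the pairs. Hence the state $(A,X_c^A,Y_A,\Gamma_A)$ has defect at most $\kappa(\bt)+T\delta^3$. By (W2), its weight is at least $a_c$. So the induction hypothesis applies to it with the vector $\bt[c\to s']$. If it yields a clique in a color other than $c$, we are done. Otherwise, we get a $c$-clique $S'$ of this state of size $s'$.

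\medskip\noindent
\textbf{Step 4. The clique in $B$.} Let $Y_B$ be the set of $z\in B\cap Y$ that are adjacent in $\Gamma$ to every vertex of $S'$ and satisfy $\phi(x,y,z)=c$ for all distinct $x,y\in S'$. By (a) and the definition of $\Gamma_A$, we have discarded at most $T^2\delta|B|=|B|/(2M)$ vertices. So $Y_B$ is nonempty by \eqref{eq:dense}.

Let $X_B$ be the set of forks in $X_c^B$ that no vertex of $S'$ spoils. By (b), the discarded forks have $\omega_B$-measure at most $T\delta$. Let $\Gamma_B$ consist of the edges $yz$ of $\Gamma$ with $\phi(x,y,z)=c$ for all $x\in S'$. The state $(B,X_B,Y_B,\Gamma_B)$ has defect at most $\kappa(\bt)+T\delta^3$. Its weight is nonnegative and at least $w_c(B)-1/2-T\delta$, hence at least $b_c$.

Apply the induction hypothesis with $\bt[c\to s'']$. Again we are done unless we get a $c$-clique $S''$ of size $s''$. In that case, $S'\cup S''$ is a subset of $Y$ of size $t_c$ and a clique of $\Gamma$. Its triples with exactly two vertices in $S'$ have color $c$ by the definition of $Y_B$. Those with exactly two vertices in $S''$ have color $c$ by the definition of $\Gamma_B$. This proves $(*)$.
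\end{proof}

\subsection{Two and three colors}

It remains to find admissible functions.

\begin{proof}[Proof of Theorem \ref{thm:two}]
We may assume that $k\ge2$. Give the edges color $1$ and the non-edges color $2$, and let $T=\max\{s,t\}$. For $t_1,t_2\ge2$, set
$$W(t_1,t_2)=20(t_1-1)(t_2-1)-7,$$
and let $W=0$ otherwise. We check that $W$ is admissible.

Given $a_1,a_2,b_1,b_2$ as in the definition, one of the two colors satisfies $a_c+b_c\ge W(\bt)-7$. By symmetry, suppose that $c=1$, and write $\lambda=20(t_2-1)$. Let $s'$ be the largest integer in $[t_1-1]$ with $W(s',t_2)\le a_1$, and let $s''=t_1-s'$. If $s''=1$, there is nothing to check. Otherwise $a_1<W(s'+1,t_2)=\lambda s'-7$, and so
$$b_1>\lambda(t_1-1)-14-(\lambda s'-7)=\lambda(s''-1)-7=W(s'',t_2).$$
Thus Lemma \ref{lem:main} applies with $M\le20st$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
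Again assume that $k\ge2$, and let $T=t$. If $t_1,t_2,t_3\ge2$, set
$$W(\bt)=14T\prod_{c=1}^3\Big(1+\frac2T\Big)^{t_c}(4T)^{\lceil\log t_c\rceil},$$
and let $W=0$ otherwise. Write $w=W(\bt)$, and let $a_c,b_c$ be as in the definition of admissibility. Consider two cases.

\begin{description}
\item[Case 1.] Some $a_c$ or $b_c$ is at least $(1-1/T)w$. Say it is $a_c$. As $(1-1/T)(1+2/T)\ge1$, we can take $s'=t_c-1$ and $s''=1$.

\item[Case 2.] All six numbers are less than $(1-1/T)w$. Then the two smallest of $a_1,a_2,a_3$ add up to at least $w/T-7\ge w/(2T)$. Hence $a_c\ge w/(4T)$ for at least two colors $c$, and the same holds for $b_c$. As there are only three colors, some $c$ satisfies both inequalities. Take $s'=\lceil t_c/2\rceil$ and $s''=\lfloor t_c/2\rfloor$. Both $\lceil\log s'\rceil$ and $\lceil\log s''\rceil$ are at most $\lceil\log t_c\rceil-1$, so $W(\bt[c\to s'])$ and $W(\bt[c\to s''])$ are at most $w/(4T)$.
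\end{description}

So $W$ is admissible. Since $W(t,t,t)\le14e^6t(4t)^{3\lceil\log t\rceil}=t^{O(\log t)}$, Lemma \ref{lem:main} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rates}]
The upper bounds are Theorems \ref{thm:two} and \ref{thm:three} and the bound of Erd\H{o}s and Rado \cite{ER}. For two colors, the random coloring on $2^{ct^2}$ vertices, where $c\le1$, has VC-dimension at most $t^2$.

The other two constructions are defined on $\{0,1\}^M$ with the lexicographic order, using a graph $G$ on $[M]$. Let $\iota(x,y)$ be the first coordinate in which $x$ and $y$ differ. The color of $x<y<z$ records whether $\iota(x,y)<\iota(y,z)$, and whether these two coordinates are adjacent in $G$. For a suitable $G$ with $M=2^{\Theta(t)}$, this $4$-coloring has no monochromatic set of size $t$ \cite{GRS}. For a suitable $G$ with $M=t^{\Theta(\log t)}$, the same is true after merging the two colors that correspond to non-edges \cite{CFS}.

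Suppose that the links of a color class shatter $\ell$ pairs, and let $Z$ be the union of these pairs. For a vertex $x$, let $z\in Z$ have the longest common prefix with $x$. The vertex $z$ and the length of this prefix determine whether $x\in Z$. They also determine $\iota(x,z')$ and the relative order of $x$ and $z'$ for every $z'\in Z\setminus\{x\}$. Hence they determine the trace of the link of $x$ on the $\ell$ pairs. So $2^\ell\le2\ell(M+1)$, and $\ell=O(\log M)$. This is $O(t)$ for four colors and $O(\log^2t)$ for three.
\end{proof}

\subsection{Higher uniformity}

Theorem \ref{thm:tower} follows by the usual stepping-down argument, as in \cite{CST,CFPSS,ER}.

\begin{proof}[Proof of Theorem \ref{thm:tower}]
We use induction on $r$, assuming only that the hypergraph $\mathcal{H}$ formed by the first color has VC-dimension at most $k$. The case $r=3$ is Theorem \ref{thm:two}. Let $r\ge4$ and $\ell=\lceil\tw_{r-2}(C_{r-1}kt^2\log t)\rceil$. If $C_r$ is large enough, then $\mathcal{H}$ has at least $(2\ell^{rk})^\ell$ vertices.

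Let $U_0=V(\mathcal{H})$. For $i=1,\dots,\ell$, pick $v_i\in U_{i-1}$. Classify the other vertices of $U_{i-1}$ by the traces of their links on the $(r-1)$-element subsets of $\{v_1,\dots,v_i\}$, and let $U_i$ be the largest class. By the Sauer--Shelah lemma, there are at most $\ell^{rk}$ classes. So $U_\ell$ contains a vertex $z$.

The link of $z$ induces on $\{v_1,\dots,v_\ell\}$ an $(r-1)$-uniform hypergraph of VC-dimension at most $k$. By induction, it has a clique or an independent set of size $t$. For $i_1<\dots<i_r$, the set $\{v_{i_1},\dots,v_{i_r}\}$ is an edge of $\mathcal{H}$ if and only if $\{v_{i_1},\dots,v_{i_{r-1}},z\}$ is. So the same $t$ vertices form a clique or an independent set of $\mathcal{H}$.
\end{proof}

\section{An algebraic construction of Ramsey hypergraphs}\label{sec:construct}

In this section, we prove Theorem \ref{thm:construct}. Following an idea of Conlon, Fox and Sudakov \cite{CFS}, we map each pair $(x,y)$ to a vertex $\chi(x,y)$ of a small Ramsey graph. A triple $x<y<z$ is an edge if $\chi(x,y)$ and $\chi(x,z)$ are adjacent. In \cite{CFS} the map $\chi$ is random. We use a polynomial instead. The point is that the property we need can be arranged over the algebraic closure of a small field, at a cost that does not depend on the extension field in which we later work.

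\subsection{Avoiding algebraic constraints}

Let $\F$ be a finite field with $p$ elements and algebraic closure $\overline{\F}$, and let $w=(w_1,\dots,w_m)$ be variables. A \emph{constraint of degree $\Delta$} consists of
\begin{itemize}
\item a set $I\subset[m]$,
\item further variables $z=(z_1,\dots,z_a)$, where $a\le|I|-m/12$, and
\item for each $i\in I$, a polynomial $g_i\in\F[w,z]$ of degree at most $\Delta$ that involves no $w_j$ with $j\in I\setminus\{i\}$.
\end{itemize}
A point $w\in\F^m$ \emph{satisfies} the constraint if there is $z\in\overline{\F}^a$ with the following property. For every $i\in I$, substituting $z$ and $(w_j)_{j\notin I}$ into $g_i$ gives a nonzero univariate polynomial that has $w_i$ as a root.

We find a point satisfying no constraint from a given list by computing an annihilating polynomial. Such dimension counts are standard in algebraic complexity; see, for example, Kumar and Volk \cite{KV}. What matters here is that the codimension is linear in $m$, so that a field of polynomial size suffices.

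\begin{lemma}\label{lem:avoid}
Let $\Delta\ge m\ge2$ and $p\ge\Delta^{100}$. Given at most $\Delta^m$ constraints of degree $\Delta$, one can find deterministically, in time $p^{O(m)}$, a point of $\F^m$ that satisfies none of them.
\end{lemma}

\begin{proof}
Let $\mathcal{V}$ be the space of polynomials in $\F[w]$ of degree less than $p$ in each variable, so that $\dim\mathcal{V}=p^m$.

Fix a constraint and numbers $d_i\in[\Delta]$ for $i\in I$, such that the coefficient $h_i$ of $w_i^{d_i}$ in $g_i$ is a nonzero polynomial. Let $\tilde g_i$ be the part of $g_i$ of degree at most $d_i$ in $w_i$. For $0\le u<p$, long division in the variable $w_i$ gives
$$h_i^pw_i^u\equiv\rho_{i,u}\pmod{\tilde g_i},$$
where $\rho_{i,u}$ has degree less than $d_i$ in $w_i$ and total degree at most $2p\Delta$. For $f\in\mathcal{V}$, let $\rho(f)$ be obtained by replacing, in every monomial and for every $i\in I$, the factor $w_i^u$ by $\rho_{i,u}$. The map $\rho$ is linear, and
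\begin{equation}\label{eq:cong}
\rho(f)\equiv f\prod_{i\in I}h_i^p\pmod{(\tilde g_i)_{i\in I}}.
\end{equation}
The polynomial $\rho(f)$ has degree less than $\Delta$ in each $w_i$ with $i\in I$. It has degree less than $4p\Delta m\le p\Delta^4$ in each of the remaining $m-|I|+a\le11m/12$ variables. So the equation $\rho(f)=0$ amounts to at most $\Delta^{5m}p^{11m/12}$ linear conditions on $f$.

Impose these conditions for all constraints and all choices of $(d_i)_{i\in I}$. Their number is at most $\Delta^{7m}p^{11m/12}<p^m$. By Gaussian elimination, we find a nonzero $f\in\mathcal{V}$ meeting all of them. By the bound on its degrees, $f$ does not vanish on all of $\F^m$, and exhaustive search gives $w$ with $f(w)\ne0$. All this takes time $p^{O(m)}$.

Suppose that $w$ satisfies one of the constraints, with witness $z$. Let $d_i\ge1$ be the degree of the univariate polynomial obtained from $g_i$. At the point $(w,z)$, every $\tilde g_i$ vanishes and no $h_i$ does. Then \eqref{eq:cong} gives $f(w)=0$, a contradiction.
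\end{proof}

\subsection{A polynomial that takes many values}

\begin{lemma}\label{lem:poly}
Let $K=8n$, where $n$ is a positive integer. In deterministic time $K^{O(K^2)}$, one can find a field $\F$ of characteristic $2$ and size $K^{O(1)}$, and a polynomial $\chi$ over $\F$ in $2n$ variables of degree $K^{O(1)}$, with the following property. For all $X,Y\subset\overline{\F}^n$ of size $K$, there is $x\in X$ such that $\chi(x,\cdot)$ takes more than $K/2$ values on $Y$.
\end{lemma}

\begin{proof}
Set $E=K^2/2$, $m=6E$ and $\Delta=K^{10}$. Let $\F$ have order $p$, a power of two with $\Delta^{100}\le p<2\Delta^{100}$. Choose distinct $\gamma_i\in\F$ for $0\le i<K^5$. For $v\in\overline{\F}^{2n}$, define
$$\ell_i(v)=\sum_{h=1}^{2n}\gamma_i^{h-1}v_h\qquad\text{and}\qquad\Phi_v(\beta)=\sum_{i=0}^{K^5-1}\sum_{j=0}^{K^2-1}\ell_i(v)^j\beta^{iK^2+j}.$$
Two distinct points have the same value under fewer than $2n$ of the forms $\ell_i$. Hence, given $K^2$ distinct points $v$, some $\ell_i$ is injective on them. By the Vandermonde determinant, the $K^2$ corresponding polynomials $\Phi_v$ are linearly independent over $\overline{\F}$. We look for $\chi$ in the form
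$$\chi(x,y)=\sum_{s=1}^{3E}\alpha_s\Phi_{(x,y)}(\beta_s),\qquad w=(\alpha,\beta)\in\F^m.$$

Suppose that the required property fails for $X=\{x_1,\dots,x_K\}$ and $Y=\{y_1,\dots,y_K\}$. Then for each $i\in[K]$, there are $K/2$ indices $j$, each with a partner $j'<j$, such that $\chi(x_i,y_j)=\chi(x_i,y_{j'})$. Call the resulting list of $E$ triples $(i,j,j')$ a \emph{pattern}. There are at most $(K+1)^{K^2}$ patterns. Let $P_1,\dots,P_E$ be the polynomials $\Phi_{(x_i,y_j)}-\Phi_{(x_i,y_{j'})}$ given by the pattern. They are linearly independent, because for each $i$ the pairs $jj'$ form a forest. Moreover,
\begin{equation}\label{eq:system}
\sum_{s=1}^{3E}\alpha_sP_e(\beta_s)=0\qquad\text{for all }e\in[E].
\end{equation}
Let $z$ be the list of the $2nK=E/2$ coordinates of the points $x_i$ and $y_j$. Each $P_e(\beta_s)$ is a polynomial in $(z,\beta_s)$ of degree at most $2K^7$, determined by the pattern. Consider two cases.

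\begin{description}
\item[Case 1.] The $E\times3E$ matrix $(P_e(\beta_s))$ has rank $E$. Choose a set $S$ of $E$ linearly independent columns, and apply Cramer's rule to \eqref{eq:system}. For each $s\in S$, we get an equation that is linear in $\alpha_s$, with nonzero leading coefficient. Its coefficients are polynomials in $z$, $\beta$ and $(\alpha_{s'})_{s'\notin S}$, and its total degree is at most $2K^7E+1\le\Delta$. Thus $w$ satisfies a constraint with $|I|=E$ and $a=E/2$, which depends only on the pattern and $S$.

\item[Case 2.] The rank is less than $E$. Then for some nonzero $\lambda\in\overline{\F}^E$, every $\beta_s$ is a root of the nonzero polynomial $\sum_e\lambda_eP_e$. With $(z,\lambda)$ as the further variables, $w$ satisfies a constraint with $|I|=3E$ and $a=3E/2$, which depends only on the pattern.
\end{description}

In both cases $a\le|I|-m/12$. There are at most $(K+1)^{K^2}(2^{3E}+1)\le\Delta^m$ such constraints, and they can be listed in time $p^{O(m)}$. Lemma \ref{lem:avoid} provides $w$ satisfying none of them, in time $p^{O(m)}=K^{O(K^2)}$.
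\end{proof}

\subsection{The hypergraph}

\begin{lemma}\label{lem:base}
For every large $K$ divisible by $8$, one can construct, in deterministic time $K^{O(K^2)}$, a $3$-uniform hypergraph on at least $2^{K^2/40}$ vertices with no clique or independent set of size $2K$.
\end{lemma}

\begin{proof}
Take $\F$ and $\chi$ from Lemma \ref{lem:poly}, and an extension $\F'$ of $\F$ with $2^{K/5}\le|\F'|\le2^{K/4}$. In the random graph on $\F'$, the expected number of cliques and independent sets of size $K/2$ is less than $1$. So the method of conditional expectations gives, in time $2^{O(K^2)}$, a graph $G$ on $\F'$ with no such set.

Order $(\F')^{K/8}$ arbitrarily, and let $x<y<z$ be an edge if $\chi(x,y)$ and $\chi(x,z)$ are distinct and adjacent in $G$. Given $2K$ vertices, let $X$ consist of the first $K$ and $Y$ of the last $K$. For some $x\in X$, the set $\chi(x,Y)$ has more than $K/2$ elements, so it spans both an edge and a non-edge of $G$. Hence $X\cup Y$ spans both an edge and a non-edge of the hypergraph.
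\end{proof}

To make the running time polynomial, we enlarge the hypergraph by a product of stepping-up type, in which the sizes of cliques only add up.

\begin{lemma}\label{lem:product}
Let $\mathcal{H}$ be a $3$-uniform hypergraph on $[N_0]$ whose cliques and independent sets have size at most $t$. For every $h\ge1$, there is a $3$-uniform hypergraph on $[N_0]^h$ whose cliques and independent sets have size at most $ht$. Whether a triple is an edge can be decided by comparing its coordinates and consulting at most one triple of $\mathcal{H}$.
\end{lemma}

\begin{proof}
Order $[N_0]^h$ lexicographically, and let $\iota(x,y)$ be the first coordinate in which $x$ and $y$ differ. A triple $x<y<z$ is an edge if $\iota(x,y)<\iota(y,z)$, and a non-edge if $\iota(x,y)>\iota(y,z)$. If both equal $i$, it is an edge exactly when $\{x_i,y_i,z_i\}$ is an edge of $\mathcal{H}$.

Group the vertices of a clique by their first coordinate. These coordinates form a clique of $\mathcal{H}$, so there are at most $t$ groups. Every group but the last is a single vertex, since two vertices of one group and a vertex of a later group form a non-edge. By induction on $h$, applied to the last group, the clique has size at most $ht$. For independent sets, argue in the same way with the first group in place of the last.
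\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:construct}]
We may assume that $N$ is large. Let $K$ be the least multiple of $8$ with $K^2\log K\ge40\log N$, and let $h=\lceil\log K\rceil$. Apply Lemma \ref{lem:product} to the hypergraph of Lemma \ref{lem:base}, and keep the first $N$ vertices. This takes time $K^{O(K^2)}+N^{O(1)}=N^{O(1)}$. All cliques and independent sets have size at most $2Kh=O(\sqrt{\log N\log\log N})$. For the second statement, use Lemma \ref{lem:base} alone, with the least multiple $K$ of $8$ such that $K^2\ge40\log N$.
\end{proof}

\section{Concluding remarks}

Our results do not decide the conjecture of Erd\H{o}s. A general coloring can have VC-dimension close to $\log N$, and then Theorem \ref{thm:two} says nothing. They do weaken the main evidence for it, since the doubly exponential bound for four colors already holds in a class where the two-color problem is singly exponential. This makes it natural to ask whether $R_3(t;2)=2^{t^{O(1)}}$ and $R_3(t;3)=2^{t^{O(\log t)}}$. The VC-dimension is used only to obtain the tree in Lemma \ref{lem:tree}. A first case to consider would be colorings in which the color of a triple is determined by a coloring of its three pairs with $2^{t^{O(1)}}$ colors.

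For semi-algebraic hypergraphs of large fixed complexity, Theorem \ref{thm:tower} and the construction in \cite{CFPSS} show that
$$\tw_{r-1}(\Omega(t))\le R_r^{n,d,m}(t)\le\tw_{r-1}(O(t^2\log t)).$$
We do not know the correct exponent of $t$.

Finally, it would be nice to remove the factor $\sqrt{\log\log N}$ from the polynomial-time bound in Theorem \ref{thm:construct}. This would follow if the polynomial in Lemma \ref{lem:poly} could be found in time $2^{O(K^2)}$.

\end{document}
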